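\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{A breakdown criterion for gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the gravity water-wave equations in two and three dimensions, and the problem of deciding from the initial data that a solution is not global. We prove that a two dimensional wave released from rest becomes singular in finite time as soon as its height exceeds $C(E/g)^{1/3}$, where $E$ is the energy and $C$ is an absolute constant. The initial surface is an arbitrary smooth graph, and overturning is not counted as a singularity: the surface must touch itself, or the solution must lose regularity. The result holds in infinite depth, where it is optimal up to the value of $C$, and in every depth above the same threshold. We also treat three dimensional ridges, and axisymmetric columns, craters and jets. The main tool is a Morawetz estimate whose weight depends on the velocity potential.
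\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The water-wave equations}
We study the potential flow of an ideal fluid under gravity, without surface tension. Points are written $X=(x,y)\in\R^d\times\R$ with $d=1$ or $d=2$, and $e$ is the upward unit vector. The fluid occupies a region $\Omega(t)$ between a free surface $\Sigma(t)$ and a bottom $\{y=-h\}$, which is absent if $h=\infty$. The velocity is $u=\nabla\phi$, its vertical component is $v=\partial_y\phi$, and the pressure is $P$. The surface moves with the fluid, and
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\Delta\phi=0,\qquad \partial_t\phi+\tfrac12|u|^2+P+gy=0 &&\text{in }\Omega(t),\\
&P=0 &&\text{on }\Sigma(t),\\
&v=0 &&\text{on }\{y=-h\},
\end{aligned}
\right.
\end{equation}
where $g>0$. The initial domain is
\[
\Omega(0)=\{-h<y<\eta_0(x)\},
\]
with $\eta_0>-h$ smooth and vanishing at infinity. The initial potential $\phi_0$ is the harmonic extension of its trace $\psi_0$ on $\Sigma(0)$. At later times $\Sigma(t)$ need not be a graph. Three features of the problem are relevant here.

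\begin{itemize}
\item \textbf{Energy.} With $\Omega_*=\{-h<y<0\}$, the conserved energy is
\begin{equation}\label{energy}
E=\frac12\int_{\Omega(t)}|u|^2\,dX+g\int_{\Omega(t)\,\triangle\,\Omega_*}|y|\,dX .
\end{equation}
If the fluid is released from rest, that is $\phi_0=0$, then $E=\frac g2\|\eta_0\|_{L^2}^2$.

\item \textbf{Scaling.} A change of the time unit makes $g=1$. The equations are then still invariant under
\begin{equation}\label{scaling}
\phi\to\lambda^{-3}\phi(\lambda t,\lambda^2X),\qquad \Omega(t)\to\lambda^{-2}\Omega(\lambda t),
\end{equation}
which multiplies $E$ by $\lambda^{-2(d+2)}$. Thus $(E/g)^{1/(d+2)}$ is a length.

\item \textbf{The Cauchy problem.} Local well-posedness in Sobolev spaces was proved by Wu \cite{Wu97,Wu99} in infinite depth, for surfaces which may overhang, and by Lannes \cite{Lannes} in finite depth. In infinite depth, small, smooth and localized data give global solutions; see \cite{GMS,Wu11} for $d=2$ and \cite{AD,IT,IP} for $d=1$.
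\end{itemize}

\subsection{Formation of singularities}
Much less is known about large waves. Many breaking criteria have been proposed on the basis of experiments and computations, see \cite{Bar} and the references there, and \cite{LHD} for breaking caused by falling jets. On the mathematical side, continuation criteria such as \cite{dP,WZ,Wu15} list quantities which must degenerate at a singularity, but do not show that one occurs.

The known singular solutions of \eqref{ww} are obtained by construction. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} showed that a graph can overturn, the solution remaining smooth. Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} constructed splash singularities, where the surface touches itself, and Coutand and Shkoller \cite{CS} did so in three dimensions. These splashes are produced by solving backward for a short time from the moment of contact, so the initial surface is already overturned and close to self-intersection. That a graph can evolve into a splash is stated as a conjecture in \cite{CCFGG2}. Recent constructions for related problems include corner formation with surface tension \cite{CCGGP} and the collapse of an enclosed cavity in a rotational flow \cite{LY}.

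Another approach is to contradict global existence by means of integral identities. In this way Sideris \cite{Sid} obtained the spreading of a drop, and Alazard and Zuily \cite{AZ} obtained growth estimates when $g\le0$. Finite time results of this kind were given by Zhou \cite{Zhou}, for a fluid confined by lateral walls and under a positivity condition on the data, and by Coutand \cite{Cou}, for a two-phase problem with surface tension. To our knowledge, no explicit condition on the data is known to force a singularity for \eqref{ww} on open water. This is so even for the Cauchy--Poisson problem, in which a hump is released from rest. Our aim is to give such a condition.

\subsection{Classical solutions}
We work in the following class, which involves no quantitative bound on the geometry.

\begin{definition}\label{d:sol}
A solution of \eqref{ww} on $[0,T]$ is called classical if:
\begin{enumerate}
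\item $\Sigma(t)$ is a smooth embedded hypersurface, and the flow of $u$ is a $C^1$ family of diffeomorphisms $\Ob(0)\to\Ob(t)$ taking $\Sigma(0)$ onto $\Sigma(t)$;
\item $\phi$ is $C^2$ in $(t,X)$ up to the boundary;
\item $u\to0$ and $P+gy\to0$ as $|X|\to\infty$, uniformly in $t$;
\item the energy \eqref{energy} is finite and constant.
\end{enumerate}
It is called symmetric if $\Omega(t)$ and $\phi$ are invariant under all orthogonal transformations of $x$.
\end{definition}

The solutions which the local theory associates with data $\eta_0,\psi_0\in H^\infty(\R^d)$ are classical for as long as they remain in high Sobolev spaces and the surface does not touch itself. By uniqueness, they are symmetric if the data are. We say that the data \emph{break down by time $T$} if they admit no classical solution on $[0,T]$.

\subsection{The main results}
Our first result concerns two dimensional waves of arbitrary shape.

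\begin{theorem}[Waves released from rest]\label{t:rest}
There is an absolute constant $C_0$ with the following property. Let $d=1$ and $\phi_0=0$, and set $\ell=C_0(E/g)^{1/3}$. If
\[
\sup\eta_0>\ell\qquad\text{and}\qquad \ell\le h\le\infty,
\]
then the data break down by time $\sqrt{2\ell/g}$.
\end{theorem}

This is a special case of the next theorem, which allows an initial velocity and covers ridges in three dimensions. For $0<L\le\ell$ we define a vertical segment or rectangle by
\[
W=\{0\}\times[\ell/2,\ell]\quad(d=1),\qquad
W=\{0\}\times[-L,L]\times[\ell/2,\ell]\quad(d=2),
\]
with the convention that $L=\ell$ if $d=1$.

\begin{theorem}[Ridges]\label{t:ridge}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $\ell\le h\le\infty$ and $T=\sqrt{2\ell/g}$. Assume that $W\subset\Omega(0)$, that
\begin{equation}\label{small}
E\le\epsilon_0\,g\,\ell^2L^d,\qquad \|\phi_0\|_{L^\infty}^2\le\epsilon_0\,g\,\ell^3,
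\end{equation}
and that for each $X\in W$ we have
\begin{equation}\label{slow}
\phi_0(X)-\phi_0(X')<\frac{|X-X'|^2}{2T}\qquad\text{for all }X'\in\Sigma(0).
\end{equation}
Then the data break down by time $T$.
\end{theorem}

For symmetric flows we can drop \eqref{slow}, and treat craters and jets as well as columns. We write $s_\pm=\max(\pm s,0)$.

\begin{theorem}[Symmetric waves]\label{t:sym}
There is an absolute constant $C_1$ with the following property. Let $h=\infty$ and $d\in\{1,2\}$. Consider symmetric data, let $v_0$ be the initial vertical velocity at the point $(0,\eta_0(0))$, and set
\[
\ell_0=(E/g)^{\frac1{d+2}}+\big(\|\phi_0\|_{L^\infty}^2/g\big)^{\frac13}.
\]
If
\begin{equation}\label{symcond}
|\eta_0(0)|+g^{-1}(v_0)_+^2>C_1\ell_0,
\end{equation}
then there is no symmetric classical solution on $[0,T]$, where $T=C_1\sqrt{(\ell_0+\eta_0(0)_-)/g}$.
\end{theorem}

\begin{corollary}\label{c:ex}
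Let $h=\infty$. For all sufficiently large $A$, the Sobolev solution has a finite lifespan for each of the following data:
\begin{enumerate}
\item $(Af,0)$, where $d=1$ and $f\in C_c^\infty(\R)$ is positive somewhere;
\item $(Af,0)$, where $f\in C_c^\infty(\R^d)$ is radial and $f(0)\ne0$;
\item $(\eta_0,A\psi_0)$, where $\eta_0,\psi_0\in C_c^\infty(\R^d)$ are radial and $v_0>0$.
\end{enumerate}
Moreover, for $0\le s\le\frac12$, the set of $\eta_0\in C_c^\infty(\R)$ such that $(\eta_0,0)$ breaks down in finite time contains a subset which is open and dense for the $H^s$ norm.
\end{corollary}

Some comments on these statements are in order.

\begin{remark}[Optimality]
Let $d=1$ and $h=\infty$. By \cite{AD,IP} there is a global solution with $\phi_0=0$ and $\sup\eta_0>0$, and by \eqref{scaling} it can be given any energy. Together with Theorem~\ref{t:rest}, this shows that the supremum of the initial heights of the global solutions released from rest with energy $E$ equals $C_*(E/g)^{1/3}$, with $0<C_*<\infty$.
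\end{remark}

\begin{remark}[Stability]
Condition \eqref{slow} holds if $\|\phi_0\|_{L^\infty}<\operatorname{dist}(W,\Sigma(0))^2/(4T)$. Hence the breakdown in Theorem~\ref{t:rest} persists, in infinite depth and with an arbitrarily small loss in the time, under perturbations of $(\eta_0,\psi_0)$ which are small in $L^\infty$ and change the energy little.
\end{remark}

\begin{remark}[What is not proved]
The argument is by contradiction and does not identify the singularity. In particular it does not decide between a splash and a loss of regularity, and so it does not settle the conjecture of \cite{CCFGG2}. For $d=2$, the bound \eqref{small} forces the cross-section of the hump to be thin compared with its length. Round columns are covered only when they are axisymmetric.
\end{remark}

The proof rests on the following mechanism. Because the pressure is positive, a column released from rest is never uncovered by the free surface: its freely falling copy stays inside the fluid. When this copy passes below the rest level, it carries a potential much lower than that of the surrounding water. We show that, if the energy is small, very little momentum can cross the level sets of the potential which separate the two. The surrounding water then has nothing to balance its hydrostatic pressure, and must accelerate more than its energy allows.

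To make this precise we use the multiplier method of Morawetz \cite{Mor}. Density and flux identities for the momentum were used by Alazard, Ifrim and Tataru \cite{AIT,AIT2} to prove local energy decay for water waves, under a uniform smallness assumption. Here no such assumption is available. Instead we let the multiplier depend on the potential, so that all error terms are controlled by the energy alone.

\subsection{Plan of the paper}
Section~\ref{s:laws} contains the balance laws. In Section~\ref{s:main} we reduce the theorems to two comparison lemmas and a lower bound for the energy. The lemmas are proved in Section~\ref{s:fall}. The Morawetz estimate is the subject of Section~\ref{s:mor}, and the last section uses it to obtain the lower bound. Throughout, $C$ and the constants implicit in $\lesssim$ are absolute.

\section{Positivity of the pressure and local balance laws}\label{s:laws}

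From now on $g=1$. With $D_t=\partial_t+u\cdot\nabla$, the equations give
\begin{equation}\label{Dt}
D_t\phi=\tfrac12|u|^2-P-y,\qquad D_tu=-\nabla P-e .
\end{equation}
By Definition~\ref{d:sol}(3), the displacement of a particle tends to zero as its initial position tends to infinity, uniformly in $t$. Hence the set $\{(t,X):X\in\Ob(t)\}$ is closed, and
\begin{equation}\label{far}
\limsup_{|X|\to\infty,\ X\in\Ob(t)}y\le0\qquad\text{uniformly in }t .
\end{equation}
The first lemma is the well known fact behind the Taylor sign condition, see \cite{Wu97,Wu99}.

\begin{lemma}\label{l:P}
Every classical solution satisfies $P\ge0$.
\end{lemma}

\begin{proof}
Since $\partial_t\phi$ is harmonic, $\Delta P=-|\nabla u|^2\le0$. We have $P=0$ on $\Sigma(t)$, and $\liminf P\ge0$ at infinity by Definition~\ref{d:sol}(3) and \eqref{far}. A negative infimum would therefore be attained on the bottom. This is impossible, because $D_tv=0$ there, so that $\partial_yP=-1$.
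\end{proof}

Most of the work is done at a fixed scale. We call a classical solution on $[0,10]$ \emph{normalized} if
\[
h\ge3,\qquad \|\phi_0\|_{L^\infty}\le1,\qquad E\le1 .
\]
For such a solution we set
\begin{equation}\label{wq}
\kappa=11-t\in[1,11],\qquad w=\phi-\kappa y,\qquad q=\tfrac12|u|^2-\kappa v .
\end{equation}
The function $w$ is harmonic, $\nabla w=u-\kappa e$, and $q=\frac12|\nabla w|^2-\frac12\kappa^2$. Since $\kappa'=-1$, the equations \eqref{Dt} become
\begin{equation}\label{Dw}
D_tw=q-P,\qquad D_t\nabla w=-\nabla P,\qquad D_tq=-\nabla w\cdot\nabla P+\kappa .
\end{equation}
We need two balance laws, one for the energy and one for the momentum, both weighted by a function of $w$.

\begin{lemma}\label{l:energy}
Let $f$ be a smooth function and $\gamma\in\R$. The density $f(w)(q+\gamma)$ satisfies
\begin{multline*}
D_t\big(f(w)(q+\gamma)\big)+\dv\big(f(w)P\nabla w\big)\\
=f'(w)\Big[q^2+\gamma q+P\big(\tfrac12|\nabla w|^2+\tfrac12\kappa^2-\gamma\big)\Big]+\kappa f(w).
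\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{Dw}, the first term on the left is
\[
f'(w)(q-P)(q+\gamma)+f(w)(\kappa-\nabla w\cdot\nabla P).
\]
As $w$ is harmonic, the second is $f'(w)P|\nabla w|^2+f(w)\nabla w\cdot\nabla P$. We add the two and use $|\nabla w|^2-q=\frac12|\nabla w|^2+\frac12\kappa^2$.
\end{proof}

\begin{lemma}\label{l:mom}
Let $k$ be a smooth function. Wherever the vector field $m=m(X)$ is smooth and divergence free, the density $k(w)\,u\cdot m$ satisfies
\begin{multline*}
D_t\big(k(w)\,u\cdot m\big)+\dv\big(k(w)Pm\big)\\
=-k(w)\,m\cdot e+k'(w)\big(q\,u\cdot m-\kappa P\,m\cdot e\big)+k(w)\,u\cdot(u\cdot\nabla)m .
\end{multline*}
\end{lemma}

\begin{proof}
The first term on the left is
\[
k'(w)(q-P)\,u\cdot m-k(w)(\nabla P+e)\cdot m+k(w)\,u\cdot(u\cdot\nabla)m,
\]
and the second is $k'(w)P\,(u-\kappa e)\cdot m+k(w)\nabla P\cdot m$.
\end{proof}

On the right side of both identities, the pressure appears only where the weight is not constant. We will integrate them using $\frac{d}{dt}\int_{\Omega(t)}F\,dX=\int_{\Omega(t)}D_tF\,dX$, valid for $C^1$ functions $F$ with bounded support. We will also use that, by \eqref{energy},
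\begin{equation}\label{vol}
\|u\|_{L^2(\Omega(t))}^2\le2E,\qquad
\big|(\Omega(t)\,\triangle\,\Omega_*)\cap\{|y|\ge s\}\big|\le E/s\quad(s>0).
\end{equation}

\section{Finite time breakdown for gravity waves}\label{s:main}

Here we prove the main results, assuming Proposition~\ref{p:cut} and Lemmas~\ref{l:fall} and~\ref{l:axis} below. The central notion is the following.

\begin{definition}
A compact set $S\subset\R^d$ is a cut for a normalized solution if
\[
w<-4\quad\text{on}\quad\Ob(t)\cap\big(S\times[-2,-1]\big),\qquad 9\le t\le10 .
\]
\end{definition}

The intersection is allowed to be empty. In still water one has $w>0$ at these depths. A cut cannot be sustained with little energy:

\begin{proposition}\label{p:cut}
There is an absolute constant $c_0\in(0,1]$ such that the following holds for every normalized solution.
\begin{enumerate}
\item[(a)] If $d=1$ and $\{0\}$ is a cut, then $E\ge c_0$.
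\item[(b)] If $d=2$, $0<a\le1$ and $\{0\}\times[-a,a]$ is a cut, then $E\ge c_0a^2$.
\item[(c)] If $d=2$, the solution is symmetric and $\{0\}$ is a cut, then $E\ge c_0$.
\end{enumerate}
\end{proposition}

Cuts are produced by the next two lemmas.

\begin{lemma}\label{l:fall}
Consider a classical solution on $[0,T]$. Let $0\le t\le T$ and $y>-h$, and assume that $X=(x,y+t^2/2)$ lies in $\Omega(0)$ and satisfies \eqref{slow}. Then $(x,y)\in\Omega(t)$ and
\[
\phi(t,x,y)\le\phi_0(X)-ty-\tfrac16t^3 .
\]
\end{lemma}

\begin{lemma}\label{l:axis}
Consider a symmetric classical solution on $[0,T]$, with $h=\infty$. Then
\[
\Ob(t)\cap\{x=0\}=\{0\}\times\big(-\infty,\,Z(t)-t^2/2\big],
\]
where $Z\in C^2([0,T])$, $Z(0)=\eta_0(0)$ and $Z'(0)=v_0$. Moreover:
\begin{enumerate}
\item[(i)] $Z$ is convex;
\item[(ii)] $Z(t)\ge Z(0)-2\sqrt{t\|\phi_0\|_{L^\infty}}$;
\item[(iii)] if $y+st/2\le Z(s)$ for $0\le s\le t$, then $\phi(t,0,y)\le\phi_0(0,y)-ty-\frac1{24}t^3$.
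\end{enumerate}
\end{lemma}

\subsection{Proof of Theorems~\ref{t:rest} and~\ref{t:ridge}}
Assume the hypotheses of Theorem~\ref{t:ridge} with $\epsilon_0=\frac12\,50^{-4}c_0$, and suppose that there is a classical solution on $[0,T]$. The hypotheses are scale invariant, so we may take $g=1$ and $\ell=50$. Then $T=10$. With $a=L/50\le1$, the bounds \eqref{small} give
\[
E\le\tfrac12c_0a^d,\qquad\|\phi_0\|_{L^\infty}\le1,
\]
so the solution is normalized. Let $S=\{0\}$ if $d=1$, in which case $a=1$, and let $S=\{0\}\times[-a,a]$ if $d=2$.

Take $x\in S$, $y\in[-2,-1]$ and $t\in[9,10]$. Then $y+t^2/2\in[25,50]$, so $(x,y+t^2/2)\in W$. By Lemma~\ref{l:fall} and $t+\kappa=11$,
\[
w(t,x,y)\le1-11y-\tfrac16t^3\le23-\tfrac{729}{6}<-4 .
\]
Thus $S$ is a cut, and Proposition~\ref{p:cut} gives $E\ge c_0a^d$, a contradiction.

Theorem~\ref{t:rest} follows with $C_0=\epsilon_0^{-1/3}$. Indeed, after a translation we have $\eta_0(0)>\ell$, so $W\subset\Omega(0)$, and \eqref{small} and \eqref{slow} hold because $\phi_0=0$. \qed

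\subsection{Proof of Theorem~\ref{t:sym}}
Condition \eqref{symcond} implies $\ell_0>0$. Fix $K\ge1$ with $K^{-3}<c_0$, and choose units in which $g=1$ and $K\ell_0=1$. Then $E<c_0$ and $\|\phi_0\|_{L^\infty}\le1$. Set
\[
D=\eta_0(0)_-,\qquad\Lambda=60+\sqrt D,
\]
and suppose that there is a symmetric classical solution on $[0,10\Lambda]$. For $1\le\lambda\le\Lambda$, the rescaled solution \eqref{scaling} is normalized and has energy below $c_0$. By Proposition~\ref{p:cut}, $\{0\}$ is not a cut for it. We deduce two facts:
\begin{align}
&\text{for each $\lambda\in[1,\Lambda]$ there is $t\in[0,10\lambda]$ with }Z(t)<5\lambda t-\lambda^2;\label{A}\\
&\text{there is $t\in[9,10]$ with }Z(t)>0.\label{B}
\end{align}
The rescaling replaces $Z$ by $\lambda^{-2}Z(\lambda\,\cdot)$, so it is enough to check \eqref{A} for $\lambda=1$. If $Z(s)\ge5s-1$ on $[0,10]$, then Lemma~\ref{l:axis}(iii) applies to all $y\in[-2,-1]$ and $t\in[9,10]$. It gives $w(t,0,y)\le23-\frac{729}{24}<-4$, so $\{0\}$ would be a cut. If \eqref{B} failed, then $\{0\}\times[-2,-1]$ would be disjoint from $\Ob(t)$ for $9\le t\le10$, and again $\{0\}$ would be a cut.

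\medskip
\textbf{(i) The height.} By Lemma~\ref{l:axis}(ii),
\begin{equation}\label{Zlow}
Z(t)\ge Z(0)-7,\qquad0\le t\le10 .
\end{equation}
Comparing with \eqref{A} for $\lambda=1$, we obtain $\eta_0(0)<56$.

\medskip
\textbf{(ii) The velocity.} We claim that $Z'(10)<5\Lambda$. Otherwise \eqref{Zlow} and convexity give
\[
Z(t)\ge-D-7+5\Lambda(t-10),\qquad0\le t\le10\Lambda .
\]
Since $\Lambda^2-50\Lambda=\Lambda(10+\sqrt D)\ge D+7$, this contradicts \eqref{A} for $\lambda=\Lambda$. In particular $v_0=Z'(0)<5\Lambda$.

\medskip
\textbf{(iii) The depth.} If $D>0$, then \eqref{B} and convexity give $Z'(10)\ge D/10$. By the previous step $D<3000+50\sqrt D$, so $D\le10^4$. Hence in all cases $\Lambda\le160$ and $v_0<800$.

\medskip
We have shown that $|\eta_0(0)|+(v_0)_+^2\le10^6=10^6K\ell_0$. As $10\Lambda\le610\sqrt{K\ell_0+D}$, the theorem holds with $C_1=10^6K$. \qed

\subsection{Proof of Corollary~\ref{c:ex}}
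In all three cases $E=O(A^2)$ and $\|\phi_0\|_{L^\infty}=O(A)$, so $\ell$ and $\ell_0$ are $O(A^{2/3})$. In the three cases respectively, $\sup\eta_0$, $|\eta_0(0)|$ and $v_0$ are positive multiples of $A$. We apply Theorem~\ref{t:rest} in the first case and Theorem~\ref{t:sym} in the others.

For the last assertion consider the set defined by $\sup\eta_0>C_0(\frac12\|\eta_0\|_{L^2}^2)^{1/3}$. It is open, since $\eta_0\mapsto\sup\eta_0$ is lower semicontinuous for the $L^2$ norm. It is dense, since there are functions in $C_c^\infty(\R)$ with arbitrarily small $H^{1/2}$ norm and arbitrarily large maximum. \qed

\section{The freely falling frame}\label{s:fall}

\subsection{Two inequalities for the potential}
In the coordinates $\tilde X=X+\frac12t^2e$, the fluid occupies $\tilde\Omega(t)=\Omega(t)+\frac12t^2e$, and its potential and velocity are
\begin{equation}\label{tilde}
\tilde\phi(t,\tilde X)=\phi(t,X)+ty+\tfrac16t^3,\qquad\tilde u=\nabla\tilde\phi=u+te .
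\end{equation}
Gravity disappears from the Bernoulli equation, which now reads
\[
\partial_t\tilde\phi+\tfrac12|\tilde u|^2=-P .
\]
By Lemma~\ref{l:P}, $\tilde\phi$ is a subsolution of the Hamilton--Jacobi equation, with equality on the free surface. We use this as in the proof of the Hopf--Lax formula, see \cite[Section 3.3]{Evans}.

Suppose first that the straight path $X+sV$ lies in the closure of $\tilde\Omega(s)$ for $0\le s\le t$. The derivative of $\tilde\phi$ along it is $-\frac12|\tilde u|^2-P+V\cdot\tilde u\le\frac12|V|^2$. Therefore
\begin{equation}\label{upper}
\tilde\phi(t,X+tV)\le\phi_0(X)+\tfrac12t|V|^2 .
\end{equation}
Next let $\xi(s)$ be the trajectory, in the new frame, of a particle of the free surface. The derivative of $\tilde\phi$ along it is $\frac12|\xi'|^2$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{lower}
\tilde\phi(t,\xi(t))\ge\phi_0(\xi(0))+\frac{|\xi(t)-\xi(0)|^2}{2t}.
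\end{equation}

\subsection{Proof of Lemma~\ref{l:fall}}
We claim that $X\in\tilde\Omega(s)$ for $0\le s\le t$. Otherwise let $t_1\in(0,t]$ be the first time when this fails. Since $y>-h$, the point $X$ is then on the free surface, so $X=\xi(t_1)$ for some surface particle. By \eqref{upper} with $V=0$ and \eqref{lower},
\begin{equation}\label{first}
\phi_0(\xi(0))+\frac{|X-\xi(0)|^2}{2t_1}\le\tilde\phi(t_1,X)\le\phi_0(X).
\end{equation}
This contradicts \eqref{slow} and proves the claim. Now \eqref{upper} gives $\tilde\phi(t,X)\le\phi_0(X)$, which by \eqref{tilde} is the stated bound. \qed

\subsection{Proof of Lemma~\ref{l:axis}}
The flow commutes with the symmetries, so it maps $\Ob(0)\cap\{x=0\}$ onto $\Ob(t)\cap\{x=0\}$. The latter set is therefore a half-line, whose top is a fixed particle of the free surface. We define $Z$ by writing its trajectory in the falling frame as $\xi(t)=(0,Z(t))$.

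By \eqref{Dt}, $Z''=-\partial_yP$ at this particle. The pressure vanishes there and is nonnegative below it, so $Z''\ge0$. This proves (i).

For (ii), assume that $z=Z(t)<Z(0)$, and let $t_1\le t$ be the first time at which $Z$ equals $z$. The point $X=(0,z)$ lies in the closure of $\tilde\Omega(s)$ for $s\le t_1$, so \eqref{first} holds. It gives $(Z(0)-z)^2\le4t\|\phi_0\|_{L^\infty}$.

For (iii), we apply \eqref{upper} with $X=(0,y)$ and $V=\frac t2e$. This gives
\[
\phi(t,0,y)+ty+\tfrac16t^3=\tilde\phi(t,0,y+t^2/2)\le\phi_0(0,y)+\tfrac18t^3,
\]
as required. \qed

\section{A Morawetz estimate in the potential variable}\label{s:mor}

The next estimate shows that the region where $w$ is low has small volume. It also controls, on a layer between two level sets of $w$, the pressure and a quantity which is quartic in the velocity. Neither is bounded by the energy at a fixed time.

\begin{proposition}\label{p:mor}
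Every normalized solution satisfies
\[
\sup_{0\le t\le10}\big|\{X\in\Omega(t):w\le-3\}\big|
+\int_0^{10}\!\!\int_{\Omega(t)\cap\{-4\le w\le-3\}}(q^2+P)\,dXdt\lesssim E .
\]
\end{proposition}

Here and in the next section we use the elementary inequality
\begin{equation}\label{sq}
(F')^2\le2\|F''\|_{L^\infty}F\qquad\text{for }0\le F\in C^2(\R).
\end{equation}

\begin{proof}
Fix a smooth function $f$ with $f=1$ on $(-\infty,-5]$, $f=0$ on $[-2,\infty)$ and $f'<0$ on $(-5,-2)$. By \eqref{Dt} and Definition~\ref{d:sol}(3), $D_t\phi\to0$ at infinity. Since $\phi_0\ge-1$, this and \eqref{far} give $\liminf w\ge-1$ at infinity, uniformly in $t$. Hence $f(w)$ has bounded support, and we may set
\[
M(t)=\int_{\Omega(t)}f(w)\,dX,\qquad J(t)=\int_{\Omega(t)}f(w)\big(q+\tfrac14\big)\,dX .
\]
We have $0\le f\le1$ and $-11|u|\le q\le\frac12|u|^2+11|u|$. By \eqref{vol} and the Cauchy--Schwarz inequality, $\int f(w)|u|\,dX\le\sqrt{2EM}$. Therefore
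\begin{equation}\label{JM}
\tfrac18M-CE\le J\le C(M+E).
\end{equation}
At time $0$, the inequality $w<-2$ forces $y>1/11$. Thus $M(0)\le11E$ by \eqref{vol}, and $J(0)\lesssim E$.

We now integrate the identity of Lemma~\ref{l:energy} over $\Omega(t)$, with $\gamma=\frac14$. The flux through $\Sigma(t)$ vanishes, because $P=0$ there. If $h<\infty$, the outward flux through the bottom has density $f(w)P\,\nabla w\cdot(-e)=\kappa f(w)P\ge0$, and we discard it. Since $f'\le0$, $P\ge0$ and $\frac12\kappa^2-\frac14\ge\frac14$, we obtain
\begin{align*}
J'+\int_{\Omega(t)}|f'(w)|\big(q^2+\tfrac14P\big)\,dX
&\le-\frac14\int_{\Omega(t)}|f'(w)|\,q\,dX+11M\\
&\le\frac{11}4\int_{\Omega(t)}|f'(w)||u|\,dX+11M .
\end{align*}
By \eqref{sq}, $(f')^2\lesssim f$, so the right side is at most $C(E+M)$. Integrating in time and using \eqref{JM},
\[
M(t)+\int_0^t\!\!\int_{\Omega(s)}|f'(w)|(q^2+P)\,dXds\lesssim E+\int_0^tM(s)\,ds .
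\]
By Gronwall's inequality the left side is $O(E)$ on $[0,10]$. Finally, $f$ has a positive lower bound on $(-\infty,-3]$, and so does $|f'|$ on $[-4,-3]$.
\end{proof}

\section{The multiplier and the error estimates}\label{s:cut}

It remains to prove Proposition~\ref{p:cut}. We test the momentum equation against a divergence free field which issues horizontally from the cut and then turns upward. Gravity does work of unit size against this field, while every other term is small with the energy or has a favorable sign.

\subsection{The multiplier}
Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. In each of the three cases we construct a smooth function $\rho\ge0$ on $\R^d$, nonzero and independent of $a$, and a horizontal field $\mu$ which is smooth outside the cut $S$. Both are supported in $\{|x|\le2\}$, and
\begin{equation}\label{mu}
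\dv_x\mu=-\rho\qquad\text{in }\R^d\setminus S .
\end{equation}

\textbf{Case (a).} We take $\mu=\chi(x)1_{\{x>0\}}$ and $\rho=-\chi'$.

\smallskip
\textbf{Case (b).} We take $\rho=-\chi'(x_1)\chi(|x_2|)$, write $\rho_s(x)=s^{-2}\rho(x/s)$, and set
\[
\mu=\frac1a\,\chi\Big(\frac{x_1}a\Big)\chi\Big(\frac{|x_2|}a\Big)1_{\{x_1>0\}}\,(1,0)+\int_a^1x\,\rho_s(x)\,\frac{ds}s .
\]
Outside $S$ the first term has divergence $-\rho_a$. Since $\dv_x(x\rho_s)=-s\,\partial_s\rho_s$, the second has divergence $\rho_a-\rho$. This gives \eqref{mu}. Moreover $|x\rho_s|\lesssim s^{-1}$ and $|\nabla(x\rho_s)|\lesssim s^{-2}$, so
\begin{equation}\label{mubound}
|\mu|\lesssim a^{-1},\qquad|\nabla\mu|\lesssim a^{-2}\qquad\text{outside }S .
\end{equation}
The same bounds hold in case (a), with $a=1$.

\smallskip
\textbf{Case (c).} With $r=|x|$, we take $\mu=\chi(r)\,x/r^2$ and $\rho=-\chi'(r)/r$.

\medskip
Next fix smooth nondecreasing functions $b$ and $k$ such that
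\[
b=0\text{ on }(-\infty,-2],\quad b=1\text{ on }[-1,\infty),\qquad
k=0\text{ on }(-\infty,-4],\quad k=1\text{ on }[-3,\infty),
\]
and a function $0\le\theta\in C_c^\infty((9,10))$ with integral one. The multiplier is
\[
m(x,y)=\big(b'(y)\mu(x),\ b(y)\rho(x)\big).
\]
By \eqref{mu}, it is smooth and divergence free outside $S\times[-2,-1]$. Since $S$ is a cut, the closed set $\{(t,X):X\in\Ob(t),\ w\ge-4\}$ lies at a positive distance from $[9,10]\times S\times[-2,-1]$. Hence, for $9\le t\le10$, the weight $k(w)$ vanishes near the singularities of $m$, and Lemma~\ref{l:mom} holds throughout $\Ob(t)$.

The set $\Omega(t)\cap\operatorname{supp}m$ is bounded, by \eqref{far}. By \eqref{vol} its measure satisfies
\begin{equation}\label{supp}
|\Omega(t)\cap\operatorname{supp}m|\le|\{|x|\le2,\ -2\le y\le1\}|+E\lesssim1 .
\end{equation}
We multiply the identity of Lemma~\ref{l:mom} by $\theta$ and integrate. There are no boundary terms, since $P=0$ on $\Sigma(t)$ and $m=0$ near the bottom. Writing $\iint$ for $\int_9^{10}\int_{\Omega(t)}dXdt$, we find
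\begin{equation}\label{id}
\iint\theta\,k(w)\,b\rho=Err_1+Err_2+Err_3,
\end{equation}
where
\begin{align*}
Err_1&=\iint\theta'\,k(w)\,u\cdot m,\\
Err_2&=\iint\theta\,k'(w)\big(q\,u\cdot m-\kappa P\,b\rho\big),\\
Err_3&=\iint\theta\,k(w)\,u\cdot(u\cdot\nabla)m .
\end{align*}

The integrand on the left of \eqref{id} is nonnegative. On $Q=\{|x|\le2,\ -1\le y\le-\frac12\}$ we have $b=1$. The part of $Q$ outside $\Omega(t)$ has measure at most $2E$ by \eqref{vol}, and the part where $k(w)\ne1$ has measure $O(E)$ by Proposition~\ref{p:mor}. Consequently
\begin{equation}\label{main}
\frac12\int_{\R^d}\rho\,dx\le CE+Err_1+Err_2+Err_3 .
\end{equation}
The left side is a positive absolute constant.

\subsection{Proof of Proposition~\ref{p:cut}(a) and (b)}
By \eqref{mubound}, we have $|m|\lesssim a^{-1}$ and $|\nabla m|\lesssim a^{-2}$ where $k(w)\ne0$. With \eqref{vol} and \eqref{supp} this gives
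\[
|Err_1|\lesssim a^{-1}\sqrt E,\qquad|Err_3|\lesssim a^{-2}E .
\]
The function $k'$ is supported in $[-4,-3]$. Hence Proposition~\ref{p:mor} and the Cauchy--Schwarz inequality give $|Err_2|\lesssim a^{-1}E$. Since $a\le1$, \eqref{main} yields
\[
1\lesssim\sqrt{E/a^2}+E/a^2,
\]
that is, $E\gtrsim a^2$. \qed

\subsection{Proof of Proposition~\ref{p:cut}(c)}
Now $m$ is unbounded near the axis, but the most singular term has a good sign. Let $u_r$ be the radial velocity, and set
\[
G=\iint\theta\,k(w)\,b'(y)\chi(r)\,\frac{u_r^2}{r^2}\ge0 .
\]
This is finite, as $k(w)b'(y)$ vanishes near the axis. The components of $m$ are $m_r=b'\chi/r$ and $m_y=b\rho$. The velocity has no angular component, so
\begin{align*}
u\cdot(u\cdot\nabla)m&=u_r^2\,\partial_rm_r+u_rv\,(\partial_ym_r+\partial_rm_y)+v^2\,\partial_ym_y\\
&\le-b'\chi\,\frac{u_r^2}{r^2}+|b''|\chi\,\frac{|u_r|}r\,|v|+C|u|^2 .
\end{align*}
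By \eqref{sq} we have $(b'')^2\lesssim b'$, $(k')^2\lesssim k$ and $(\theta')^2\lesssim\theta$. The first of these gives
\[
Err_3\le-G+C\sqrt{GE}+CE .
\]
For the other two terms we use $|u\cdot m|\le b'\chi|u_r|/r+b\rho|v|$. The bound on $k'$ and Proposition~\ref{p:mor} give
\[
|Err_2|\lesssim\sqrt{GE}+E .
\]
In $Err_1$ we split the radial contribution at a radius $R\in(0,1]$. By the bound on $\theta'$, the region $r<R$ contributes at most
\[
C\sqrt G\,\Big(\int_{\{r<R\}}b'(y)\,dX\Big)^{1/2}\lesssim R\sqrt G .
\]
By \eqref{vol} and \eqref{supp}, the region $r\ge R$ and the vertical component together contribute $O(R^{-1}\sqrt E)$.

We insert these estimates in \eqref{main}, and use the term $-G$ to absorb those containing $\sqrt G$. The outcome is
\[
1\lesssim R^2+R^{-1}\sqrt E+E .
\]
Taking for $R$ a small absolute constant, we conclude that $E\gtrsim1$. \qed

\begin{thebibliography}{99}

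\bibitem{AD} T.~Alazard and J.-M.~Delort, Global solutions and asymptotic behavior for two dimensional gravity water waves, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

\bibitem{AIT} T.~Alazard, M.~Ifrim and D.~Tataru, A Morawetz inequality for water waves, \emph{Amer. J. Math.} 144 (2022).

\bibitem{AIT2} T.~Alazard, M.~Ifrim and D.~Tataru, A Morawetz inequality for gravity-capillary water waves at low Bond number, \emph{Water Waves} 3 (2021).

\bibitem{AZ} T.~Alazard and C.~Zuily, Virial theorems and equipartition of energy for water-waves, arXiv:2304.07872.

\bibitem{Bar} X.~Barthelemy et al., On a unified breaking onset threshold for gravity waves in deep and intermediate depth water, arXiv:1508.06002.

\bibitem{CCGGP} A.~Carballeira, G.~Castro-L\'opez, E.~Garc\'ia-Ju\'arez, J.~G\'omez-Serrano and M.~Pasquariello, Self-similar solutions for capillary water waves, arXiv:2611.31192.

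\bibitem{CCFGG} A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and J.~G\'omez-Serrano, Finite time singularities for the free boundary incompressible Euler equations, \emph{Ann. of Math.} 178 (2013).

\bibitem{CCFGG2} A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and J.~G\'omez-Serrano, Structural stability for the splash singularities of the water waves problem, arXiv:1401.6419.

\bibitem{CCFGL} A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and M.~L\'opez-Fern\'andez, Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves, \emph{Ann. of Math.} 175 (2012).

\bibitem{Cou} D.~Coutand, Finite time singularity formation for moving interface Euler equations, arXiv:1701.01699.

\bibitem{CS} D.~Coutand and S.~Shkoller, On the finite-time splash and splat singularities for the 3-D free-surface Euler equations, \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{Evans} L.~C.~Evans, \emph{Partial Differential Equations}, second edition, American Mathematical Society, 2010.

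\bibitem{GMS} P.~Germain, N.~Masmoudi and J.~Shatah, Global solutions for the gravity water waves equation in dimension 3, \emph{Ann. of Math.} 175 (2012).

\bibitem{IT} M.~Ifrim and D.~Tataru, Two dimensional water waves in holomorphic coordinates II: global solutions, \emph{Bull. Soc. Math. France} 144 (2016).

\bibitem{IP} A.~Ionescu and F.~Pusateri, Global solutions for the gravity water waves system in 2d, \emph{Invent. Math.} 199 (2015).

\bibitem{Lannes} D.~Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem{LHD} M.~S.~Longuet-Higgins and D.~G.~Dommermuth, On the breaking of standing waves by falling jets, \emph{Phys. Fluids} 13 (2001).

\bibitem{LY} T.~Luo and S.~Yang, Cavity collapse and vorticity gradient blow-up in free-boundary Euler flow, arXiv:2611.16868.

\bibitem{Mor} C.~S.~Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. London Ser. A} 306 (1968).

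\bibitem{dP} T.~de Poyferr\'e, Blow-up conditions for gravity water-waves, arXiv:1407.6881.

\bibitem{Sid} T.~C.~Sideris, Spreading of the free boundary of an ideal fluid in a vacuum, \emph{J. Differential Equations} 257 (2014).

\bibitem{WZ} C.~Wang and Z.~Zhang, Break-down criterion for the water-wave equation, arXiv:1303.6029.

\bibitem{Wu97} S.~Wu, Well-posedness in Sobolev spaces of the full water wave problem in 2-D, \emph{Invent. Math.} 130 (1997).

\bibitem{Wu99} S.~Wu, Well-posedness in Sobolev spaces of the full water wave problem in 3-D, \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem{Wu11} S.~Wu, Global wellposedness of the 3-D full water wave problem, \emph{Invent. Math.} 184 (2011).

\bibitem{Wu15} S.~Wu, A blow-up criteria and the existence of 2d gravity water waves with angled crests, arXiv:1502.05342.

\bibitem{Zhou} Y.~Zhou, Formulation of finite-time singularity for free-surface Euler equations, arXiv:1211.4299.

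\end{thebibliography}

\end{document}
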